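\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{indentfirst}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wt}{\widetilde}
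\newcommand{\wh}{\widehat}

\title{Symplectic Four-Manifolds of General Type\\ Not Related by Luttinger Surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that compact K\"ahler surfaces of negative sectional curvature are
homologically rigid under Luttinger surgery. Any symplectic manifold reached
from such a surface by finitely many Luttinger surgeries and deformations maps
to it by a homology equivalence, with arbitrary local coefficients, that matches
the first Chern classes. In particular, two ball quotients are related by these
operations only if they are biholomorphic.

The one hundred fake projective planes have the same characteristic numbers and
are therefore pairwise unrelated. Each is unrelated even to its conjugate, which
has the same underlying smooth manifold. This gives a negative answer to a
question of Auroux for minimal surfaces of general type with their canonical
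symplectic forms. It also shows that Iida's two Stein fillings remain distinct
after any sequence of Luttinger surgeries. The proof follows the infinite cyclic
covers through the sequence, using the classification of fillings of
$S^1\times S^2$ and a family of holomorphic planes.
\end{abstract}

\section{Introduction}

A closed symplectic four-manifold has a few classical invariants: its smooth
type, its first Chern class, and the cohomology class of its form. It is a
central problem to decide how much of the symplectic structure they determine.
The sharpest version is Problem~4.96 of the K3 list \cite{K3}, read for closed
manifolds.

\begin{question}[Closed form of K3 Problem 4.96]\label{q:k3}
Can a closed four-manifold carry two cohomologous symplectic forms that are not
related by any diffeomorphism?
\end{question}

Iida \cite{Iida} solved a relative version. He removes a bicanonical curve from
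a fake projective plane and shows that the resulting Stein filling is not
symplectomorphic to its conjugate, although the two have contactomorphic
boundaries and equal first Chern classes.

Question~\ref{q:k3} is not settled here. We show instead that the same surfaces
answer a companion question about closed manifolds, in which the invariants are
only numerical and the equivalence relation is much larger.

Luttinger surgery \cite{Luttinger,ADK} reglues a neighborhood of a Lagrangian
torus and produces a new symplectic four-manifold. It preserves the numbers
\begin{equation}\label{eq:numbers}
 c_1^2,\qquad c_2,\qquad c_1\cdot[\omega],\qquad [\omega]^2 ,
\end{equation}
but it can change the topology drastically. For example, a few such surgeries
turn the symmetric square of a genus three curve into a simply connected
manifold \cite{FPS}. Auroux asked whether nothing else survives \cite{Auroux}.

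\begin{question}[Auroux]\label{q:auroux}
Suppose that two closed integral symplectic four-manifolds have the same numbers
\eqref{eq:numbers}. Can one be obtained from the other by a sequence of
Luttinger surgeries?
\end{question}

Read literally, this has a negative answer for reasons that lie outside the
general type case. Ho and Li \cite{HoLi} proved that Luttinger surgery preserves
minimality and the symplectic Kodaira dimension, and that it does not change a
manifold of Kodaira dimension $-\infty$. Dai, Hao and Ning \cite{DHN} use these
results to give explicit counterexamples. These obstructions cannot separate two
minimal manifolds of general type, and we know of no earlier obstruction that
does.

We call two closed symplectic four-manifolds \emph{Luttinger equivalent} if they
are joined by a finite sequence of Luttinger surgeries, symplectomorphisms, and
deformations of the symplectic form. Each torus is chosen in the manifold
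produced by the preceding steps, so it may cross the regions where earlier
surgeries took place. Deformations need not preserve the cohomology class.
Allowing them only makes inequivalence harder to prove.

\begin{problem}[Main problem]\label{prob:main}
Find two minimal symplectic four-manifolds of general type that have the same
numbers \eqref{eq:numbers} and are not Luttinger equivalent. Can they be complex
surfaces with K\"ahler forms in the canonical class? Can they moreover have the
same underlying smooth manifold?
\end{problem}

\begin{theorem}[Main theorem]\label{thm:main}
Let $S$ be a compact K\"ahler surface of negative sectional curvature, and let
$X$ be a closed symplectic four-manifold that is Luttinger equivalent to $S$.
Then there is a map $f\colon X\to S$ of degree one with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The map $f$ is surjective on fundamental groups, and
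\[
 f_*\colon H_*(X;f^*\mathcal L)\longrightarrow H_*(S;\mathcal L)
\]
is an isomorphism for every local coefficient system $\mathcal L$ on $S$.
\item One has $f^*c_1(S)=c_1(X)$ in $H^2(X;\Z)$.
\item Every Lagrangian torus in $X$ on which $f$ is not null-homotopic bounds an
embedded solid torus, and Luttinger surgery along it does not change the
diffeomorphism type of $X$.
\item There is no Lagrangian Klein bottle in $X$.
\item If $X$ is also a K\"ahler surface of negative sectional curvature, then $f$
is a homotopy equivalence. If $X$ and $S$ are both ball quotients, then $f$ is
homotopic to a biholomorphism.
\end{enumerate}
\end{theorem}

The theorem applies to all smooth compact quotients of the complex two-ball, and
also to surfaces that are not locally symmetric, such as that of Mostow and Siu
\cite{MostowSiu}. By part (i), none of them is Luttinger equivalent to a simply
connected manifold. In particular, no sequence of Luttinger surgeries turns a
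fake projective plane into a homotopy $\mathbb{CP}^2$, or even changes its first
homology. By part (iv), nothing changes if the Klein bottle surgeries studied in
\cite{DHN} are added to the list of operations.

\begin{corollary}[Solution of the Main problem]\label{cor:closed}
Two compact ball quotients, with any K\"ahler forms, are Luttinger equivalent if
and only if they are biholomorphic. Consequently, the one hundred fake projective
planes, with K\"ahler forms in their canonical classes, all have
\[
 \bigl(c_1^2,\ c_2,\ c_1\cdot[\omega],\ [\omega]^2\bigr)=(9,\ 3,\ -9,\ 9)
\]
and are pairwise Luttinger inequivalent. For each such surface $(S,\omega)$, the
forms $\omega$ and $-\omega$ on the same smooth manifold are Luttinger
inequivalent.
\end{corollary}

There is a relative consequence. Let $S$ be a fake projective plane with a
K\"ahler form in the canonical class. It contains a smooth bicanonical curve $D$,
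of genus $28$ and square $36$; see \cite[Section~3]{Iida}. Let $W(S)$ be the
complement of a standard open symplectic disk-bundle neighborhood of $D$. This is
a Liouville domain of Stein type \cite{Biran}. It fills the Boothby--Wang
structure on the circle bundle of Euler number $-36$ over a surface of genus
$28$. Up to Liouville homotopy, the two fillings in \cite{Iida} are $W(S)$ and
$W(\overline S)$.

\begin{corollary}[Fillings]\label{cor:stein}
Let $S$ and $S'$ be fake projective planes that are not biholomorphic, for example
a conjugate pair. No sequence of rescalings, interior Luttinger surgeries, and
deformations supported in the interior turns $W(S)$ into a manifold
symplectomorphic to $W(S')$.
\end{corollary}

The difficulty in Theorem~\ref{thm:main} is the iteration. After one surgery we
no longer know the fundamental group, and there is no K\"ahler metric to work
with. We therefore isolate a property of the covers associated with cyclic
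subgroups of $\pi_1(S)$ and show that every step preserves it. The property is
that their compact subsets embed symplectically in $T^*S^1\times\C$.

Since $\pi_1(S)$ contains no $\Z^2$, a Lagrangian torus has trivial or infinite
cyclic image in it. In the first case, the classification of fillings of
$S^1\times S^2$ forces all lifts of the torus to be homologically unlinked. In the
second case, the torus bounds a family of holomorphic planes. These planes cannot
meet one another, because in the cover the family runs off to infinity. They
sweep out a solid torus, along which the surgery can be undone in the relevant
covers, up to compact modifications.

Several ingredients have predecessors in $\R^4$. Luttinger \cite{Luttinger}
combined surgery with a classification of fillings to determine the framing of a
Lagrangian torus, and Lemma~\ref{lem:unlinked} is an equivariant form of his
argument. For linking of Lagrangian tori in $\R^4$, see C\^ot\'e \cite{Cote}.
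The production of holomorphic planes by stretching the neck, and of solid tori
from families of planes, follows Cieliebak and Mohnke \cite{CM} and Dimitroglou
Rizell, Goodman and Ivrii \cite{DGI}. Proposition~\ref{prop:base} is a weak
analogue, for cyclic covers, of McDuff's theorem on universal covers of
nonpositively curved K\"ahler manifolds \cite{McDuff}.

\subsection*{Organization}

Section~\ref{sec:conventions} recalls Luttinger surgery and the classification of
fillings, and defines the property, called admissibility, that is carried through
the sequence. Section~\ref{sec:base} verifies it for $S$ and shows that
deformations preserve it. Section~\ref{sec:trivial} treats tori with trivial image
in $\pi_1(S)$. Section~\ref{sec:planes} constructs the solid torus bounded by a
torus with infinite cyclic image, and Section~\ref{sec:cyclic} treats surgery
along such a torus. Section~\ref{sec:proof} proves the Main theorem and its
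corollaries. Section~\ref{sec:further} lists what remains open.

\section{Conventions and preliminaries}\label{sec:conventions}

Symplectic manifolds carry the symplectic orientation. Homology and cohomology
have integer coefficients unless otherwise stated. A \emph{deformation} is a
smooth path of symplectic forms.

\subsection*{Luttinger surgery}

A Lagrangian torus $T$ has a neighborhood $\nu T=T\times B$ with
\[
 \omega=dp_1\wedge dx+dp_2\wedge dy .
\]
Here $q=(x,y)\in\R^2/\Z^2$, and $p=(p_1,p_2)$ lies in a small disk $B$. We write
$\mu$ for the meridian of $T$. For a cycle $\alpha$ in $T$, we write $\alpha^\parallel$
for its push-off into $T\times\{p\}$, where $p\neq0$.

Let $v\in H_1(T)=\Z^2$, not necessarily primitive. Choose a segment $I$ in the
interior of $B$. Choose a function $G(p)$, defined near $I$, that vanishes near one
endpoint and equals $\langle p,v\rangle$ plus a constant near the other. Its
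time-one map
\[
 (q,p)\longmapsto(q+\nabla G(p),\,p)
\]
is the identity near both ends of $T\times I$. \emph{Luttinger surgery along $v$}
cuts the manifold along $T\times I$ and reglues it by this map. It replaces $\nu T$
by another copy of $T^2\times B$, whose meridian is $\mu\pm v^\parallel$. The sign
is a convention, and it plays no role because $v$ is arbitrary.

The new piece is again a Lagrangian torus fibration over $B$. Two such pieces with
the same meridian differ only by adding to the form the pullback of a compactly
supported two-form on $B$; compare \cite{Duistermaat}. Up to deformation, the
result is therefore independent of $I$ and $G$, and it agrees with the surgery of
\cite{Luttinger,ADK}. The operation preserves the Euler characteristic and the
signature. It is undone by a surgery along a fiber of the new piece, so Luttinger
equivalence is symmetric.

\subsection*{The model}

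Put
\[
 V=T^*S^1\times\C ,
\]
and let $u$ be a generator of $H^1(V)$. This is the completion of the standard
Stein filling $S^1\times D^3$ of $S^1\times S^2$.

\begin{theorem}[Classification of fillings]\label{thm:fillings}
Let $N$ be a strong symplectic filling of a contact structure on $S^1\times S^2$,
with Euler characteristic zero. Then the completion of $N$ is symplectomorphic
to $V$.
\end{theorem}

\begin{proof}
The contact structure is tight, hence standard \cite{EliashbergDiscs,EliashbergMartinet}.
It is supported by the open book with annular pages and trivial monodromy. By
Wendl's theorem \cite{WendlFillings}, \cite[Chapter~9]{WendlBook}, the filling $N$
can be deformed through strong fillings to a blow-up of the standard
$S^1\times D^3$. The Euler characteristic excludes blow-ups. Since
$H^2(N,\partial N;\R)=0$, the Liouville forms near the boundary extend to
primitives along the whole deformation. This is a Liouville homotopy, so the
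completions are symplectomorphic \cite[Proposition~11.8]{CE}.
\end{proof}

\begin{corollary}\label{cor:model}
If a symplectic manifold $V'$ is obtained by modifying $V$ inside a compact set
without changing the Euler characteristic, then $V'$ is symplectomorphic to $V$.
This applies to any finite collection of Luttinger surgeries.
\end{corollary}

\subsection*{Admissible pairs}

From now on $S$ is a compact K\"ahler surface of negative sectional curvature, and
$\Gamma=\pi_1(S)$. The surface is aspherical and $\Gamma$ is torsion-free. By
Preissmann's theorem, every abelian subgroup of $\Gamma$ is cyclic.

Let $X$ be a closed symplectic four-manifold, and let $f\colon X\to S$ be a smooth
map that is surjective on fundamental groups. We write $\wt X$ for the regular
$\Gamma$-cover of $X$ induced by $f$. It need not be simply connected. For a
subgroup $Z\subset\Gamma$ we put $X_Z=\wt X/Z$.

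\begin{definition}\label{def:admissible}
The pair $(X,f)$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item The cover $\wt X$ has the homology of a point.
\item One has $f^*c_1(S)=c_1(X)$.
\item For every infinite cyclic subgroup $Z\subset\Gamma$, every compact subset of
$X_Z$ has a neighborhood $U$ with a symplectic embedding $j\colon U\to V$ such that
$j^*u$ is the restriction of a generator of $H^1(X_Z)$.
\end{enumerate}
\end{definition}

Condition (A1) has two immediate consequences. First, $X_Z$ has the homology of a
circle, and $\wt X\to X_Z$ is the infinite cyclic cover classified by a generator
of $H^1(X_Z)$. Second, the lift $\wt X\to\wt S$ of $f$ is a homology equivalence of
free $\Gamma$-complexes. It is thus a chain homotopy equivalence over $\Z[\Gamma]$,
and $f$ induces isomorphisms on homology and cohomology with all local coefficients
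coming from $S$.

\section{Cyclic covers of a negatively curved K\"ahler surface}\label{sec:base}

Let $Z\subset\Gamma$ be infinite cyclic. The axis of $Z$ projects to a closed
geodesic $c\subset S_Z$, and the normal exponential map of $c$ is a diffeomorphism
$S^1\times\R^3\to S_Z$.

\begin{proposition}\label{prop:base}
The pair $(S,\id)$ is admissible.
\end{proposition}

\begin{proof}
Only (A3) needs proof. The function $\psi=\dist(\,\cdot\,,c)^2$ is smooth and
convex. Its Hessian is positive definite away from $c$, and along $c$ its kernel is
the tangent line of $c$. On a K\"ahler manifold the Levi form of $\psi$ is
\[
 w\longmapsto\operatorname{Hess}\psi(w,w)+\operatorname{Hess}\psi(Jw,Jw).
\]
Hence $\psi$ is strictly plurisubharmonic. Its positive sublevel sets are
diffeomorphic to $S^1\times D^3$.

Since $H^2(S_Z;\R)=0$, we can write $\omega=d\lambda$ on $S_Z$. Fix $r>0$. Let
$\beta$ be a cutoff function equal to $1$ on $(-\infty,r+1]$ and to $0$ on
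$[r+2,\infty)$. Let $h$ vanish on $(-\infty,r]$ and satisfy $h'>0$ and $h''>0$ on
$(r,\infty)$. On $N=\{\psi\le r+3\}$ put
\[
 \lambda'=\beta(\psi)\,\lambda+C\,d^c(h\circ\psi).
\]
On $\{\psi\le r+1\}$, the form $d\lambda'$ is the sum of $\omega$ and a nonnegative
$(1,1)$-form. On the rest of $N$, the second term dominates when $C$ is large. Thus
$d\lambda'$ tames $J$ everywhere on $N$. Near $\partial N$ the form $\lambda'$ equals
$C\,d^c(h\circ\psi)$, so $(N,\lambda')$ is a Liouville domain.

By Theorem~\ref{thm:fillings}, the completion of $N$ is $V$. Since $d\lambda'=\omega$
on $\{\psi<r\}$, this set embeds symplectically in $V$, by a homotopy equivalence.
As $r$ is arbitrary, (A3) follows.
\end{proof}

To handle deformations we use the following form of an observation of Gromov
\cite{GromovKahler}.

\begin{lemma}[Bounded primitives]\label{lem:bounded}
The lift to $S_Z$ of a closed two-form $a$ on $S$ has a bounded primitive, which
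depends linearly and continuously on $a$.
\end{lemma}

\begin{proof}
Let the curvature be at most $-\kappa^2$. The lift of $a$ restricts to zero on $c$,
so the homotopy formula for the radial retraction onto $c$ gives a primitive $b$.
Explicitly, let $\gamma\colon[0,r]\to S_Z$ be a unit-speed geodesic leaving $c$
orthogonally. Then $b(\gamma'(r))=0$, and for $w\perp\gamma'(r)$,
\[
 b(w)=\int_0^r a\bigl(\gamma'(s),Y(s)\bigr)\,ds .
\]
Here $Y$ is the normal Jacobi field with $Y(r)=w$ that comes from a variation through
geodesics orthogonal to $c$. One has $|Y|''\ge\kappa^2|Y|$ and $|Y|'(0)\ge0$.
Therefore
\[
 |Y(s)|\le\frac{\cosh\kappa s}{\cosh\kappa r}\,|w| ,
\]
and $|b|\le\kappa^{-1}\sup|a|$.
\end{proof}

\begin{proposition}[Deformations]\label{prop:deformation}
Let $\omega_t$, $0\le t\le1$, be a deformation on $X$. If $(X,f)$ is admissible for
$\omega_0$, then it is admissible for $\omega_1$.
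\end{proposition}

\begin{proof}
Conditions (A1) and (A2) are unaffected. Since $f^*$ is an isomorphism on real
cohomology, we can write
\[
 \dot\omega_t=f^*a_t+d\beta_t ,
\]
with smooth families of closed two-forms $a_t$ on $S$ and one-forms $\beta_t$ on $X$.
The lift $X_Z\to S_Z$ of $f$ has bounded derivative. By Lemma~\ref{lem:bounded}, the
lifts of $\dot\omega_t$ to $X_Z$ have a smooth, uniformly bounded family of primitives.
The associated Moser vector field is bounded for a complete metric, so its flow exists
up to time one. Thus $(X_Z,\omega_0)$ and $(X_Z,\omega_1)$ are symplectomorphic, and
(A3) is preserved.
\end{proof}

\section{Surgery along a torus with trivial image}\label{sec:trivial}

Let $(X,f)$ be admissible, and let $T\subset X$ be a Lagrangian torus on which $f$ is
null-homotopic. Its preimage in $\wt X$ is a locally finite union of disjoint tori
$T_g=gT_1$, $g\in\Gamma$. By (A1), each $T_g$ bounds a compact three-chain. Intersecting
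with such a chain defines the linking number of $T_g$ with a disjoint loop.

\begin{lemma}[The lifts are unlinked]\label{lem:unlinked}
For every loop $\alpha\subset T_1$ and every $g\in\Gamma$, including $g=1$,
\[
 \lk(\alpha^\parallel,T_g)=0 .
\]
\end{lemma}

\begin{proof}
Choose an infinite cyclic subgroup $Z$ containing $g$, and a three-chain $\Sigma$ in
$\wt X$ bounded by $T_1$. Apply (A3) to a compact subset of $X_Z$ that contains the
images of $\Sigma$ and $\nu T_1$. The embedding $j\colon U\to V$ lifts to a
$Z$-equivariant embedding of the preimage of $U$ in $\wt X$ into the universal cover
$\R^4$ of $V$. It carries the tori $T_z$, $z\in Z$, to the lifts of a single Lagrangian
torus $L\subset V$. It also carries along the bounding chains $z\Sigma$. Hence the
numbers $\lk(\alpha^\parallel,T_z)$ are the same in $\wt X$ and in $\R^4$.

The first homology of the complement of these tori in $\R^4$ is the free module of rank
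one over the group ring $\Z[Z]$, generated by the meridian $\mu$ of $T_1$. In this module,
\[
 \alpha^\parallel=\ell\,\mu,\qquad
 \ell=\sum_{z\in Z}\lk(\alpha^\parallel,T_z)\,z\in\Z[Z].
\]

Let $V'$ be obtained from $V$ by Luttinger surgery on $L$ along $3[\alpha]$. The
homomorphism $\pi_1(V\setminus L)\to\pi_1(V)\cong\Z$ is surjective and vanishes on
$\pi_1(\partial\nu L)$. It therefore extends to a surjection $\pi_1(V')\to\Z$. The
corresponding cover of $V'$ is obtained from $\R^4$ by surgery on all the lifts of $L$,
so its first homology is
\[
 \Z[Z]/(1\pm3\ell).
\]
On the other hand, $V'\cong V$ by Corollary~\ref{cor:model}. The surjection is thus an
isomorphism, and this cover is simply connected. It follows that $1\pm3\ell$ is a unit.
The units of $\Z[Z]$ are the elements $\pm z$, and reduction modulo $3$ shows that
$1\pm3\ell=1$. Hence $\ell=0$.
\end{proof}

\begin{proposition}\label{prop:trivial}
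Let $X'$ be obtained from $X$ by a Luttinger surgery on $T$. Then there is a map
$f'\colon X'\to S$ such that $(X',f')$ is admissible.
\end{proposition}

\begin{proof}
The homomorphism $\pi_1(X\setminus T)\to\Gamma$ is surjective and vanishes on
$\pi_1(\partial\nu T)$, so it extends to $\pi_1(X')$. Since $S$ is aspherical, the
extension is induced by a map $f'$ that is homotopic to $f$ outside $\nu T$ and
null-homotopic on the new piece. The covers $\wt X'$ and $X'_Z$ arise from $\wt X$ and
$X_Z$ by performing the surgery on every component of the preimage of $T$.

\smallskip
\noindent\emph{Condition \textup{(A1)}.}
Let $E\subset\wt X$ be the complement of the interiors of the neighborhoods $\nu T_g$.
By (A1) for $X$, excision, and the Thom isomorphism,
\begin{equation}\label{eq:complement}
 \bigoplus_{g}H_{k-1}(T_g)\xrightarrow{\ \cong\ }H_k(E),\qquad
 \xi\longmapsto\mu_g\times\xi,\qquad k\ge1 .
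\end{equation}
By Lemma~\ref{lem:unlinked} and equivariance, the push-off of every loop in every $T_g$
is null-homologous in $E$. The same is true of the push-off $T_g^\parallel$ of the torus
itself. Indeed, its component in $H_1(T_h)$ under \eqref{eq:complement} is the
intersection of $T_h$ with a three-chain bounded by $T_g^\parallel$. The pairing of this
component with a loop $\alpha\subset T_h$ is
$\pm\lk(\alpha,T_g^\parallel)=\pm\lk(\alpha^\parallel,T_g)=0$.

Let $\nu'$ be the union of the new pieces in $\wt X'$, and let
$\mu'_g=\mu_g\pm v^\parallel$ be their meridians. For $k\ge1$, the map
$H_k(\partial E)\to H_k(\nu')$ is onto, and its kernel consists of the sums of Pontryagin
products $\mu'_g\times\xi$ with $\xi\in H_{k-1}(T_g)$. The difference
$\mu'_g\times\xi-\mu_g\times\xi$ is carried by $T_g^\parallel$, so it vanishes in $H_k(E)$.
By \eqref{eq:complement}, the kernel therefore maps isomorphically onto $H_k(E)$. Thus
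\[
 H_k(\partial E)\longrightarrow H_k(E)\oplus H_k(\nu')
\]
is an isomorphism for $k\ge1$. It is injective for $k=0$, since $\partial E$ and $\nu'$
have the same components. The Mayer--Vietoris sequence shows that $\wt X'$ has the
homology of a point.

\smallskip
\noindent\emph{Condition \textup{(A2)}.}
The class $c_1(X')-f'^*c_1(S)$ vanishes outside the new piece. It is therefore a multiple
of the Poincar\'e dual of the core torus $T'$ of that piece. But $f'$ is a homology
isomorphism and is null-homotopic on $T'$, so $[T']=0$.

\smallskip
\noindent\emph{Condition \textup{(A3)}.}
A compact set $K'\subset X'_Z$ meets only finitely many of the new pieces. Let
$K\subset X_Z$ be the union of the corresponding old pieces with the part of $K'$ lying
outside the new ones. Embed a neighborhood of $K$ in $V$ by (A3), and perform these
finitely many surgeries in $V$. This embeds a neighborhood of $K'$ in a manifold $V'$,
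and $V'\cong V$ by Corollary~\ref{cor:model}.

The tori involved are null-homotopic in $V$. Hence $u$ extends from their complement to a
primitive class on $V'$, which generates $H^1(V')$. Away from the new core tori, its
pullback agrees with a generator of $H^1(X'_Z)$, because both come from the given
homomorphism to $Z$. Removing a submanifold of codimension two is injective on $H^1$, so
the two classes agree on the whole neighborhood.
\end{proof}

\section{Holomorphic planes and the solid torus}\label{sec:planes}

Let $(X,f)$ be admissible, and let $T\subset X$ be a Lagrangian torus on which $f$ is not
null-homotopic. The image $Z$ of $\pi_1(T)$ in $\Gamma$ is infinite cyclic, and $T$ lifts
to a torus $\wh T\subset X_Z$. Since $X_Z$ has the homology of a circle,
\begin{equation}\label{eq:relative}
 H_2(X_Z,\wh T)\cong\ker\bigl(H_1(\wh T)\to H_1(X_Z)\bigr)\cong\Z .
\end{equation}
Let $\Delta$ be a generator whose symplectic area $A$ is nonnegative. Its boundary
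$\delta$ is a primitive class in $H_1(T)$.

\begin{lemma}[Existence of disks]\label{lem:disks}
The area $A$ is positive, and $\Delta$ has Maslov index $2$. For every compatible almost
complex structure $J$ on $X$, there is a $J$-holomorphic disk with boundary on $T$ that
lifts to a disk in the class $\Delta$.
\end{lemma}

\begin{proof}
The lifts of $J$ and $\omega$ to $X_Z$ have bounded geometry. By the monotonicity lemma
there is $R>0$ with the following property. A connected holomorphic curve that has
boundary on $\wh T$ and reaches distance $R$ from $\wh T$ has area greater than $A$ inside
the $R$-neighborhood of $\wh T$.

Apply (A3) to a compact set $K$ containing the $(R+1)$-neighborhood of $\wh T$ and a chain
representing $\Delta$. Put $L=j(\wh T)$. Then $\pi_2(V,L)\cong\Z$ is generated by the image
of $\Delta$, which has the same area and Maslov index as $\Delta$.

The torus $L$ is displaceable in $V$, and $V$ is exact. By the theorem of Gromov and
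Chekanov \cite{Chekanov}, $L$ bounds a nonconstant holomorphic disk for every compatible
almost complex structure that is standard at infinity. Thus $A>0$. By Lazzarini's theorem
\cite{Lazzarini}, there is also a somewhere injective disk, in some class $k\Delta$ with
$k\ge1$. For a generic structure, its index $k\,\mathrm{Maslov}(\Delta)-1$ is nonnegative.
Therefore $L$ is monotone, and its minimal Maslov number $m=\mathrm{Maslov}(\Delta)$ is
positive and even.

Oh's spectral sequence \cite{Oh,BiranCornea} starts from $H^*(L;\Z/2)$ and converges to
the Floer homology of $L$, which vanishes. Its $i$th differential has degree $1-im$. Since
$\dim L=2$, we must have $m=2$, and the first differential must be nonzero. This
differential counts disks of Maslov index two, so the class $\Delta$ contains a holomorphic
disk for generic almost complex structures. No bubbling is possible at the minimal area $A$,
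so it contains one for every compatible structure that is standard at infinity.

Choose such a structure that extends $j_*J$ on $j(K)$. By the choice of $R$, the disk lies
in $j(K)$. It therefore comes from $X_Z$, and it projects to the required disk in $X$.
\end{proof}

\begin{proposition}[The solid torus]\label{prop:solid}
There are an embedded solid torus $H\subset X$ with $\partial H=T$ and a fibration
$\theta\colon H\to\R/\Z$ whose fibers are symplectic disks. In suitable coordinates on a
sufficiently small neighborhood $\nu T$,
\[
 H\cap\nu T=\{p_1\ge0,\ p_2=0\},\qquad \theta=y .
\]
\end{proposition}

\begin{proof}
Choose coordinates in which the $x$-circles represent $\pm\delta$, and write
$p=e^r(\cos z,\sin z)$. Near $T$,
\[
 \omega=d\bigl(e^r(\cos z\,dx+\sin z\,dy)\bigr).
\]
Thus $X\setminus T$ has a negative cylindrical end over a three-torus. The closed Reeb
orbits correspond to the closed geodesics of the flat torus $T$. They come in Morse--Bott
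circles, and none is contractible in $\nu T$. Let $J$ be a compatible almost complex
structure on $X\setminus T$ that is cylindrical in the end and generic elsewhere.

A nonconstant finite-energy plane in $X\setminus T$ compactifies to a disk with boundary on
$T$, which lifts to $(X_Z,\wh T)$. By \eqref{eq:relative}, it represents $k\Delta$ for some
$k\ge1$ and has area $kA$. There are no nonconstant holomorphic spheres, because a sphere
lifts to $X_Z$ and $H_2(X_Z)=0$.

Let $\M$ be the space of unparametrized planes with $k=1$. After reversing $x$ if necessary,
each is asymptotic to a simple orbit $\{z=0,\ y=\text{const}\}$. Let
$\ev\colon\M\to\R/\Z$ record this constant.

\smallskip
\noindent\emph{Step 1: the space $\M$ is nonempty and compact.}
Take compatible structures on $X$ that stretch the neck around $T$ and converge to $J$ on
the complement. Lemma~\ref{lem:disks} gives a disk of area $A$ for each of them. A
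subsequence converges to a holomorphic building \cite{BEHWZ,Abbas}. Its top level lies in
$X\setminus T$ and has total area $A$.

The building is a tree, rooted at the component that carries the boundary. It cannot lie
entirely in $T^*T$, because $\delta\neq0$ in $\pi_1(T)$. A leaf other than the root is a
plane, and it lies in the top level because no Reeb orbit is contractible in $\nu T$. This
plane has area at least $A$. It is therefore the whole top level, and it belongs to $\M$.

The same argument shows that the top level of a limit of planes in $\M$ is a single plane in
$\M$. The lower levels then have the same action at both ends, so they are trivial cylinders.
Hence $\M$ is compact.

\smallskip
\noindent\emph{Step 2: the map $\ev$ is a covering.}
A plane in $\M$ is somewhere injective, because its orbit is simple. Its Maslov index is $2$.
Its Fredholm index is therefore $1$ when the orbit is free to move and $0$ when the orbit is
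fixed \cite[Section~3]{DGI}. For generic $J$, somewhere injective curves of index less than
two are immersed \cite[Corollary~3.17]{WendlTransversality}.

The normal Chern number of such a plane is $0$ for the free problem and $-1$ for the
constrained problem. By automatic transversality \cite[Theorem~1]{WendlTransversality}, an
immersed curve is regular when its index exceeds its normal Chern number. Both problems are
thus regular. It follows that $\M$ is a closed one-manifold and that $\ev$ is a local
diffeomorphism, hence a finite covering. Since the normal Chern number of the free problem is
zero, a nonzero tangent vector to $\M$ gives a normal section without zeros.

\smallskip
\noindent\emph{Step 3: all intersection numbers vanish.}
For $P,P'\in\M$, possibly equal, let $P\bullet P'$ be the intersection number obtained after
shifting the end of $P'$ by a small constant in the $z$-direction. This is the relative
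intersection number for the translation-invariant trivialization of the contact planes. It
does not change as $P$ and $P'$ move in $\M$. If $\ev(P)\ne\ev(P')$, it equals the number of
actual intersections, counted with their positive multiplicities.

The same definition applies to lifts of planes to $\wt X$, and
\[
 P\bullet P'=\sum_{g\in\Gamma}\wt P\bullet g\wt P'
\]
for fixed lifts $\wt P$ and $\wt P'$. Move $P$ repeatedly around its component of $\M$ and
lift the motion. This gives a family $\wt P_s$, $s\in\R$, with $\wt P_0=\wt P$.

By Step~2, one circuit moves the boundary of $P$ a nonzero number of times around the
$y$-circle of $T$. The $y$-circle maps to a generator of $Z$. Hence one circuit translates
the lift by a nontrivial element of $\Gamma$, which has infinite order. It follows that
$\wt P_s$ leaves every compact subset of $\wt X$ as $s\to\infty$. The number
$\wt P_s\bullet g\wt P'$ is independent of $s$ and vanishes for large $s$. Therefore
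\begin{equation}\label{eq:zero}
 P\bullet P'=0\qquad\text{for all }P,P'\in\M .
\end{equation}

\smallskip
\noindent\emph{Step 4: the planes form an embedded family.}
The relative Chern number of the normal bundle of $P$ is
$\frac12\mathrm{Maslov}(\Delta)-\chi(\C)=0$. Since the orbit is simple, the relative
adjunction formula says that $P\bullet P$ is twice the number of double points of $P$,
counted with multiplicity. By \eqref{eq:zero}, every $P\in\M$ is embedded. Also by
\eqref{eq:zero}, planes with different orbits are disjoint.

Suppose that $P\neq P'$ have the same orbit. We use Siefring's intersection pairing $i$ for
the constrained problem \cite{Siefring}, \cite[Section~4.1]{WendlTransversality}. It is
nonnegative on distinct somewhere injective curves, and it differs from $\bullet$ by a term
that depends only on the asymptotic orbits. Its adjunction formula shows that $i(P,P)$ equals
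the constrained normal Chern number $-1$. Then \eqref{eq:zero} gives
\[
 i(P,P')=i(P,P)=-1,
\]
a contradiction. Thus $\ev$ is a diffeomorphism. Together with the last assertion of Step~2,
this shows that the planes foliate a properly embedded copy of $\C\times S^1$ in
$X\setminus T$.

\smallskip
\noindent\emph{Step 5: straightening the end.}
We argue as in \cite[Section~5]{DGI}. The planes converge exponentially to trivial cylinders,
smoothly in the parameter $s=\ev(P)$. For $r\ll0$ they are therefore graphs
\[
 y=s+\eta(r,x,s),\qquad z=\zeta(r,x,s),
\]
where $\eta$ and $\zeta$ tend to zero, together with their first derivatives, as
$r\to-\infty$. Cut off $\eta$ and $\zeta$ over an $r$-interval of length one that lies far
down the end.

The new graphs are still pairwise disjoint. They are $C^1$-close to trivial cylinders and
$e^{-r}\omega$ is invariant under translation in $r$, so they are symplectic. Below the
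interval they equal $\{z=0,\ y=s\}$. The closure of their union in $X$ is the required solid
torus.
\end{proof}

\section{Surgery along a torus with infinite cyclic image}\label{sec:cyclic}

We keep the notation of Section~\ref{sec:planes}, except that $Z$ now denotes an arbitrary
infinite cyclic subgroup of $\Gamma$.

\begin{proposition}\label{prop:cyclic}
Let $X'$ be obtained from $X$ by a Luttinger surgery on $T$. Then $X'$ is diffeomorphic to
$X$, and there is a map $f'\colon X'\to S$ such that $(X',f')$ is admissible.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:deformation}, we may make any convenient choice of the segment $I$
and the function $G$ that define the surgery.

The fibers of $\theta$ are symplectic. By the neighborhood theorem for hypersurfaces, $H$ has
a two-sided collar $H\times(-\varepsilon,\varepsilon)$ on which
\begin{equation}\label{eq:collar}
 \omega=\omega|_H+ds\wedge d\theta ,
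\end{equation}
with $s=p_2$ near $T$. Let the surgery be along $v=(a,b)$. Take $I$ on the $p_1$-axis,
starting at the origin, so that $T\times I$ is a collar of the boundary in $H$. Let
$\chi(p_1)$ be $0$ near the origin and $1$ near the other end of $I$, and put
\[
 G(p)=a\int_0^{p_1}\chi+b\,\chi(p_1)\,p_2 .
\]
Then $X'$ is obtained by cutting $X$ along $H$ and regluing by the map $\Psi$ given over
$T\times I$ by
\begin{equation}\label{eq:gluing}
 \Psi(x,y,p_1,s)=\bigl(x+a\chi(p_1)+b\chi'(p_1)s,\ \ y+b\chi(p_1),\ \ p_1,\ \ s\bigr),
\end{equation}
and equal to the identity over the rest of $H$.

\smallskip
\noindent\emph{Step 1: the smooth type.}
The restriction $\Psi|_H$ is a twist along a boundary-parallel torus in a solid torus. The
translation action of $T^2$ on $T\times I$ extends to an action on $H$. Rotating the inner
part of $H$ by this action gives an isotopy from $\Psi|_H$ to the identity, fixed near
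$\partial H$. Hence there is a diffeomorphism $X'\to X$ that is the identity outside a
neighborhood of $H$. Let $f'$ be its composite with $f$.

Condition (A1) is clear. Under this diffeomorphism the two first Chern classes agree outside
a neighborhood of $H$, and $H^2(X,X\setminus H)\cong H_2(H)=0$. This gives (A2).

It remains to prove (A3). The cover $X'_Z$ is obtained from $X_Z$ by regluing along every
component of the preimage of $H$. On each component we use the lift of $\Psi$ that is the
identity near the boundary. These components have pairwise disjoint collars, which form a
locally finite family. Each component is either a compact solid torus or a copy of the
universal cover $\wt H$.

\smallskip
\noindent\emph{Step 2: noncompact components.}
We show that regluing along a copy of $\wt H$ does not change the symplectic manifold. Let
$D$ be a fiber of $\theta$, with area form $\sigma$. The characteristic foliation of $H$ is
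transverse to the fibers, and on $T\times I$ it is spanned by $\partial_y$. Following it gives
coordinates $(w,\theta)\in D\times\R$ on $\wt H$ in which \eqref{eq:collar} becomes
\[
 \omega=\sigma+ds\wedge d\theta .
\]
On the boundary collar of $D$ one has $w=(x,p_1)$. The generating deck transformation of
$\wt H$ has the form
\[
 (w,\theta)\longmapsto(R(w),\theta+1),
\]
where $R$ is area-preserving and is the identity on the boundary collar. Extend $\chi$ by $1$
to a function on $D$.

The lifted gluing map is given by \eqref{eq:gluing} over the boundary collar of $D$. Over the
rest of $D$ it is therefore the $b$th power of the deck transformation. It is thus the
composite of two maps. The first is
\[
 (w,\theta,s)\longmapsto(\varphi(w),\theta,s),
\]
where $\varphi$ equals $(x,p_1)\mapsto(x+a\chi(p_1),p_1)$ on the boundary collar and $R^b$
elsewhere. The second is the time-one map of the Hamiltonian $b\,s\,\chi(w)$.

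The map $\varphi$ is an area-preserving diffeomorphism of a disk and is the identity near the
boundary. By the theorems of Smale and Moser, it is generated by a time-dependent Hamiltonian
that vanishes near $\partial D$. Consequently, the lifted gluing map is the time-one map of a
Hamiltonian $F_t(w,s)$ that is independent of $\theta$ and vanishes near $\partial D$.

Multiply $F_t$ by a function of $s$ that equals $1$ near $s=0$ and $0$ near $s=\varepsilon$.
The flow of the product preserves $s$, and it is complete. Its time-one map is a
symplectomorphism of $\wt H\times[0,\varepsilon)$. It agrees with the gluing map near $s=0$,
and with the identity near $s=\varepsilon$ and near $\partial\wt H$. Extended by the identity,
it identifies the reglued manifold with the original one.

\smallskip
\noindent\emph{Step 3: compact components.}
Apply Step~2 to all noncompact components at once. We find that $X'_Z$ is symplectomorphic to
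the manifold obtained from $X_Z$ by regluing only along the compact components. Since
$H^1(X'_Z)\cong\Z$, this identification preserves generators of $H^1$. It suffices to verify
(A3) for the latter manifold.

A compact subset meets the collars of only finitely many compact components. Use (A3) for $X$
to embed in $V$ a neighborhood of a compact set containing these collars and the rest of the
given subset. Perform the same finitely many regluings in $V$, and call the result $V'$.

The isotopy of Step~1 lifts to each compact component. It gives a diffeomorphism $V'\to V$
that is compatible with the corresponding smooth identification on the side of $X_Z$. In
particular, the Euler characteristic is unchanged, and the embedding into $V'$ satisfies the
condition on $H^1$. By Corollary~\ref{cor:model}, $V'$ is symplectomorphic to $V$. This proves
(A3).
\end{proof}

\section{Luttinger inequivalence}\label{sec:proof}

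\begin{proof}[Proof of Theorem~\ref{thm:main}]
The pair $(S,\id)$ is admissible by Proposition~\ref{prop:base}. Admissibility is preserved by
symplectomorphisms, and by deformations according to Proposition~\ref{prop:deformation}. It is
preserved by every Luttinger surgery according to Propositions~\ref{prop:trivial}
and~\ref{prop:cyclic}. By induction on the number of steps, there is a map $f\colon X\to S$
such that $(X,f)$ is admissible.

Parts (i) and (ii) follow from (A1) and (A2). The Ricci curvature of $S$ is negative, so
$c_1(S)^2>0$. Since $c_1(X)^2=c_1(S)^2$ and $f^*c_1(S)=c_1(X)$, the degree of $f$ is one.
Part (iii) is contained in Propositions~\ref{prop:solid} and~\ref{prop:cyclic}.

For part (iv), suppose that $X$ contains a Lagrangian Klein bottle. The image of its
fundamental group in $\Gamma$ is torsion-free and has an abelian, hence cyclic, subgroup of
index at most two. The image is therefore cyclic, and the Klein bottle lifts to some $X_Z$. By
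(A3), it embeds as a Lagrangian in $V$. Every compact subset of $T^*S^1$ embeds symplectically
in $\C$, so we obtain a Lagrangian Klein bottle in $\C^2$. This contradicts the theorem of
Shevchishin and Nemirovski \cite{Shevchishin,Nemirovski}.

For part (v), Luttinger equivalence is symmetric. We may therefore exchange the roles of $X$
and $S$ and obtain a map $g\colon S\to X$ that is surjective on fundamental groups. The group
$\pi_1(X)$ is torsion-free and hyperbolic, hence Hopfian \cite{Sela}. The surjection
$(g\circ f)_*$ is thus an isomorphism, and so is $f_*$. Both manifolds are aspherical, so $f$
is a homotopy equivalence.

If both are ball quotients, Mostow rigidity \cite{Mostow} shows that $f$ is homotopic to a
holomorphic or antiholomorphic diffeomorphism. An antiholomorphic one would give
$f^*c_1(S)=-c_1(X)$. This contradicts part (ii), because $c_1(X)^2>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
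Any two K\"ahler forms on a complex surface are joined by a linear deformation. Together with
Theorem~\ref{thm:main}(v), this proves the first assertion.

Fake projective planes are ball quotients with $c_1^2=9$ and $c_2=3$. They have ample canonical
bundle, and there are exactly one hundred of them up to biholomorphism
\cite{PrasadYeung,CartwrightSteger}. If $\omega$ is a K\"ahler form in the canonical class of
$S$, then $-\omega$ is a K\"ahler form in the canonical class of the conjugate surface
$\overline S$. By Kharlamov and Kulikov \cite{KK}, a fake projective plane has no
antiholomorphic diffeomorphism. Hence $S$ and $\overline S$ are not biholomorphic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stein}]
The characteristic foliation of $\partial W(S)$ consists of the fibers of a circle bundle.
Collapsing these circles is a symplectic cut \cite{Lerman}, and its result is well defined up
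to deformation. It recovers $S$, with a form obtained from the K\"ahler form by decreasing the
area of the disks normal to $D$. This form is deformation equivalent to the K\"ahler form.

The cut commutes with rescalings and with operations supported in the interior. A sequence as
in the statement would therefore make $S$ and $S'$ Luttinger equivalent, contrary to
Corollary~\ref{cor:closed}.
\end{proof}

\section{Further remarks and questions}\label{sec:further}

\begin{remark}[Relation with Problem 4.96]
The forms $\omega$ and $-\omega$ in Corollary~\ref{cor:closed} live on the same closed manifold
and have the same numbers \eqref{eq:numbers}. However, no diffeomorphism carries the class of
one to the class of the other. They therefore do not answer Question~\ref{q:k3}.
\end{remark}

\begin{remark}[The role of negative curvature]
Nonpositive curvature is not enough. A product of two curves of genus at least two contains
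Lagrangian tori whose fundamental groups inject, and surgeries along them change the first
homology \cite{FPS}. The argument above needs both the absence of $\Z^2$ in $\Gamma$ and the
standard form of the cyclic covers.
\end{remark}

\subsection*{A stronger rigidity statement}

By (A1), the kernel of $\pi_1(X)\to\pi_1(S)$ is perfect. We have not shown that it is trivial.
The only step at which it could become nontrivial is a surgery along a torus with trivial image.
For such a torus, the planes of Section~\ref{sec:planes} could not be moved to infinity in the
cover, and we prove only homological unlinking.

\begin{question}
Is every symplectic manifold that is Luttinger equivalent to a compact ball quotient deformation
equivalent to it?
\end{question}

\subsection*{The simply connected case}

Our obstruction comes from the fundamental group, and it says nothing about the following part
of Question~\ref{q:auroux}.

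\begin{question}
Are any two simply connected minimal symplectic four-manifolds of general type with the same
Chern numbers Luttinger equivalent?
\end{question}

\end{document}
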